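\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\bj}{\bar\jmath}
\newcommand{\mD}{\mathcal D}
\newcommand{\mE}{\mathcal E}
\newcommand{\mH}{\mathcal H}
\newcommand{\mL}{\mathcal L}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{\textbf{Non-integrability of periodic\\ gravity-capillary water waves}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract} We prove that the energy and the momentum are the only first integrals of the space periodic water waves equations of a $2$-dimensional ocean. Any conserved quantity which is analytic near the rest state, in some Sobolev space, is a function of these two, and the same is true for the Taylor series of any smooth one. The result holds for {\it every} value of gravity, surface tension and depth (gravity and surface tension not both zero). It includes pure gravity waves in deep water, and the values of the surface tension for which the linear frequencies are rationally independent.

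\tableofcontents

\section{Introduction and main result}

This paper classifies the analytic conservation laws of small amplitude, space periodic water waves. The fluid is $2$-dimensional, perfect, incompressible and irrotational, and fills the region $\{-h<y<\eta(t,x)\}$, $x\in\T:=\R/2\pi\Z$. In terms of $\eta$ and of the trace $\psi$ of the velocity potential on the free surface, its motion is governed by the system of Zakharov \cite{Za} and Craig-Sulem \cite{CS}
\begin{equation}\label{WW}
\left\{
\begin{aligned}
&\pa_t\eta=G(\eta)\psi,\\
&\pa_t\psi=-g\eta-\frac12\psi_x^2+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}
+\kappa\,\pa_x\Big(\frac{\eta_x}{\sqrt{1+\eta_x^2}}\Big),
\end{aligned}
\right.
\end{equation}
where $G(\eta)$ is the Dirichlet-Neumann operator. Gravity, surface tension and depth are fixed and satisfy
\begin{equation}\label{par}
g\geq0,\qquad\kappa\geq0,\qquad g+\kappa>0,\qquad0<h\leq+\infty.
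\end{equation}
The mass is conserved and $\psi$ matters only up to a constant. We therefore discard the average of the second equation and work in the space ${\bf H}^s$ of pairs $u=(\eta,\psi)\in H^s(\T)\times H^s(\T)$ with zero averages. We write \eqref{WW} as $\pa_tu=X(u)$.

Denoting by $\langle\cdot\rangle$ the average in $x$, the system is Hamiltonian with respect to the energy $H$, and it conserves the momentum $P$:
\begin{equation}\label{HP}
H:=\Big\langle\frac12\psi\,G(\eta)\psi+\frac g2\eta^2+\kappa\big(\sqrt{1+\eta_x^2}-1\big)\Big\rangle,
\qquad P:=\langle\eta\psi_x\rangle .
\end{equation}
For $s\geq4$ both are analytic near the origin of ${\bf H}^s$, see \cite{La}, \cite{BMV}. The question is whether there are other first integrals. The best known asymptotic models of \eqref{WW}, the KdV and the cubic NLS equations, have infinitely many.

For pure gravity waves in deep water, Dyachenko-Zakharov \cite{DZ} found that the four-wave interaction coefficient vanishes on all the non trivial resonances, and asked whether the system is integrable. The resulting integrable quartic normal form has been justified by Berti-Feola-Pusateri \cite{BFP}. The five-wave coefficient does not vanish, as shown by Craig-Worfolk \cite{CW} and Dyachenko-Lvov-Zakharov \cite{DLZ}, so that not all the linear actions can be continued to first integrals. See also \cite{DKZ}, and \cite{AH}, \cite{CHJL} for recent closed formulas at all orders. In the opposite direction, new constants of motion for special classes of solutions are presented in \cite{DDLZ} as evidence in favor of integrability. The {\it local} conservation laws have been classified, for $\kappa=0$, by Benjamin-Olver \cite{BO} and Olver \cite{Ol}.

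For $\kappa>0$, Berti-Montalto \cite{BM} constructed quasi-periodic standing waves for most values of $\kappa$ (see \cite{BBHM} for $\kappa=0$). They point out that the equations should not be integrable, in view of the Wilton ripples \cite{CS15}, but that this had not been proved.

The obstructions just mentioned are all {\it exact} resonances, and on the torus there are too few of them. If $g=1$, $h=\infty$ and $\kappa$ is outside a countable set, the linear frequencies of the wave numbers $1,2,\ldots$ are rationally independent, by Lemma 3.2 of \cite{BM}. The formal Birkhoff normal form then conserves the energy of each pair of wave numbers $\pm k$. Even for $\kappa=0$, $h=\infty$, it conserves the energy of all the wave numbers with a given square-free part. In finite dimension, such formal integrals are known to diverge for {\it generic} Hamiltonians (Siegel \cite{Si}), but this says nothing about a given system.

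\smallskip

We now state our result. Set
\[
\Lambda(k):=k\tanh(hk)\quad(\Lambda(k):=|k|\ \text{if }h=\infty),\qquad W(k):=(g+\kappa k^2)\Lambda(k).
\]
We call {\it mode} a pair $j=(k,\om)$ with $k\neq0$ and $\om^2=W(k)$, and {\it lattice mode} a mode with $k\in\Z$. Both signs of $\om$ are allowed. The linear part $L$ of $X$ satisfies
\begin{equation}\label{modes}
Le_j=-\ii\om e_j,\qquad e_j:=(1,-\ii\chi_j)e^{\ii kx},\qquad\chi_j:=\om/\Lambda(k).
\end{equation}
The function $u=\sum_jz_je_j$ is real if $z_{-j}=\overline{z_j}$. The quadratic part $H_2$ of $H$ and the momentum are
\begin{equation}\label{H2P}
H_2=\sum_j\om_j\chi_jz_jz_{-j},\qquad P=\sum_jk_j\chi_jz_jz_{-j}.
\end{equation}
A differentiable function $F$ on an open set of ${\bf H}^s$ is a {\it first integral} if $dF(u)[X(u)]=0$ for all the smooth $u$ in that set.

\begin{theorem}\label{thm:main}{\bf (Non-integrability of water waves)}
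Assume \eqref{par} and $s\geq4$. Let $F$ be a $C^\infty$ first integral of \eqref{WW} on a neighborhood of the origin of ${\bf H}^s$. Then there is a unique formal power series $\Phi$ in two variables such that the Taylor series of $F$ at the origin is $\Phi(H,P)$. If $F$ is real analytic, then $\Phi$ converges and
\[
F=\Phi(H,P)\qquad\text{in a neighborhood of the origin.}
\]
\end{theorem}

The obstruction appears at a finite order. Let $F=\sum_{n\geq0}F_n$ be a formal series, where $F_n$ is a homogeneous polynomial of degree $n$, identified with a symmetric $n$-linear form, on the pairs of trigonometric polynomials with zero average. We say that $F$ is {\it of order $s$} if there are constants $C_n$ such that
\begin{equation}\label{order}
|F_n(v_1e^{\ii k_1x},\ldots,v_ne^{\ii k_nx})|\leq C_n\big(\max_i|k_i|\big)^{sn}|v_1|\cdots|v_n|,\qquad v_i\in\C^2,\ k_i\in\Z\setminus\{0\}.
\end{equation}
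Nothing is assumed on the growth of the $C_n$. The Taylor series of any smooth function on ${\bf H}^s$ is of order $s$.

\begin{theorem}\label{thm:jets}{\bf (Approximate first integrals)}
Assume \eqref{par}. For all $s\geq1$ and $m\in\mathbb N$ there is $R\in\mathbb N$ with the following property. If $F$ is of order $s$ and $dF[X]$ has no terms of degree $\leq R$, then there is a polynomial $\Phi$ such that $F-\Phi(H,P)$ has no terms of degree $\leq m$.
\end{theorem}

Both theorems are deduced in section \ref{sec:relations} from Theorem \ref{thm:rel} and Lemma \ref{lem:waring}. We add some comments.

\begin{enumerate}
\item {\it Birkhoff coordinates.} The quadratic part of any smooth first integral is a linear combination of $H_2$ and $P$. Hence not a single action $|z_j|^2$, nor any finite sum of them, can be continued to a smooth first integral. In particular \eqref{WW} has no smooth Birkhoff coordinates in any Sobolev space, in contrast with KdV \cite{KP}. For $g=1$, $\kappa=0$, $h=\infty$ this answers the question of \cite{DZ} negatively in the periodic setting, and also excludes partial integrability.
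\item {\it Modified energies.} For almost every $\kappa$, normal forms of any prescribed order are constructed in \cite{BD}, \cite{BMM}, in Sobolev spaces whose index depends on that order. By Theorem \ref{thm:jets}, in a fixed Sobolev space a quadratic form which is not a combination of $H_2$ and $P$ cannot be corrected by polynomial terms so as to be conserved to an arbitrarily high order. This holds however good the diophantine properties of the linear frequencies are.
\item {\it Scope.} We do not exclude smooth first integrals which are flat at the origin. We do not treat functions defined only on a proper invariant subset, such as the even functions. The residues of \cite{DDLZ} are of this kind, since they are not defined on an open set of a Sobolev space.
\end{enumerate}

\subsection{Ideas of proof}

In the argument of Poincar\'e \cite{Po}, adapted to wave systems on $\R^d$ by Zakharov-Schulman \cite{ZS}, each exact resonance with a non zero interaction coefficient imposes a linear relation on the leading term of a first integral. We replace the exact resonances with {\it near} resonances $j_1+\ldots+j_\nu+a\approx0$ between a fixed mode $a$ and $\nu$ modes with wave numbers of size $N\to\infty$.

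\begin{enumerate}
\item {\it Tuning by a Stokes wave.} A Stokes wave of action $p$ changes the small divisor $\delta$ of the near resonance into $\delta+\Theta p+\ldots$ The corresponding coefficient of $F$ has the form $Z(p)/(\delta+\Theta p+\ldots)$. If $\Theta\neq0$, its Taylor coefficients in $p$ grow like $\delta^{-n}$, unless $Z$ almost vanishes. On the other hand \eqref{order} allows only the growth $N^{2sn}$. Therefore the relation of Poincar\'e holds up to $O(N^{-1})$ as soon as $\delta\leq N^{-\tau}$ (section \ref{sec:NF}). It is essential that $\tau$ does {\it not} depend on $\nu$.
\item {\it Interaction coefficients.} We need non zero coefficients for arbitrarily large $\nu$. At high frequency the system is scale invariant. We compute one coefficient with four or five waves, and reach large $\nu$ by gluing configurations along the poles of the coefficients (section \ref{sec:nondeg}). Adding the long wave $a$ multiplies the coefficient, at leading order, by an explicit non zero factor (section \ref{sec:long}).
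\item {\it Diophantine approximation.} For $\nu$ large the sums $j_1+\ldots+j_\nu$ are $N^{-\tau}$-dense in bounded subsets of $\Z\times\R$. The approximate relations then form an approximate Cauchy functional equation. Its linear solutions correspond to $H$ and $P$ (section \ref{sec:relations}).
\end{enumerate}

\subsection{Notation}

We set $D:=-\ii\pa_x$. Given modes $j_i=(k_i,\om_i)$ and a set of indices $S$, we write $j_S=(k_S,\om_S):=\sum_{i\in S}j_i$. The group velocity of the mode $j_i$ is $v_i:=W'(k_i)/(2\om_i)$. Subscripts as in $H_{\geq3}$ or $X_{\geq2}$ select degrees of homogeneity. We write $A\lesssim B$ if $|A|\leq CB$ with $C$ independent of $N$ and of the high modes $j_1,\ldots,j_\nu$.

\section{Functional setting}\label{sec:setting}

\subsection{Dirichlet-Neumann operator}

Set $C_{2l}:=D^{2l}$ and $C_{2l+1}:=D^{2l}\Lambda(D)$. Expanding at $y=0$ a harmonic function which satisfies the bottom condition, one gets the identity of formal series (see \cite{CS})
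\[
G(\eta)\sum_{n\geq0}\frac{\eta^n}{n!}C_n=\Lambda(D)+\sum_{n\geq1}D\frac{\eta^n}{n!}DC_{n-1}.
\]
Hence the term $G_n(\eta)$ of degree $n$ is a linear combination of operators
\begin{equation}\label{words}
m_0(D)\,\eta\,m_1(D)\cdots\eta\,m_n(D),
\end{equation}
where the $m_l$ are monomials in $k$ and $\Lambda(k)$ of total degree $n+1$, and $m_0$, $m_n$ are not constant. It follows that $H$, $P$ and all their polynomials are of order $1$ in the sense of \eqref{order}. In particular
\[
G_1=D\eta D-\Lambda\eta\Lambda,\qquad G_2=\Lambda\eta\Lambda\eta\Lambda-\tfrac12(D^2\eta^2\Lambda+\Lambda\eta^2D^2).
\]
These formulas make sense for real wave numbers. Write $\Lambda_i:=\Lambda(k_i)$ and $\Lambda_{il}:=\Lambda(k_i+k_l)$. On functions $(\eta_i,-\ii\chi_i)e^{\ii k_ix}$ with $\sum k_i=0$, the forms $V_n:=d^nH(0)$ are
\begin{align}
V_3&=\sum_{3\text{ pairs}}\chi_1\chi_2\eta_3\,(k_1k_2+\Lambda_1\Lambda_2),\label{V3}\\
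V_4&=\sum_{6\text{ pairs}}\chi_1\chi_2\eta_3\eta_4\big(k_1^2\Lambda_2+k_2^2\Lambda_1-\Lambda_1\Lambda_2(\Lambda_{13}+\Lambda_{14})\big)-3\kappa\prod_{i=1}^4k_i\eta_i,\label{V4}
\end{align}
where the sums run over the choices of the pair which plays the role of $\{1,2\}$.

\subsection{High frequency rescaling}

Changing the unit of time, we assume $\kappa=1$, and then set $\gamma:=3/2$, or $\kappa=0$, $g=1$, and then set $\gamma:=1/2$. For $N\in\mathbb N$ the substitution
\begin{equation}\label{scal}
\eta(t,x)=N^{-1}\eta'(N^\gamma t,Nx),\qquad\psi(t,x)=N^{\gamma-2}\psi'(N^\gamma t,Nx)
\end{equation}
leads to \eqref{WW} with parameters $(gN^{1-2\gamma},\kappa,Nh)$ and wave numbers in $N^{-1}\Z$. We call it the {\it rescaled system}. For $c=(k,\om)\in\R^2$ we set
\[
\hat c:=(k/N,\om/N^\gamma).
\]
If $b$ is a mode of \eqref{WW}, then $\hat b$ is a mode of the rescaled system, $\chi_{\hat b}=N^{1-\gamma}\chi_b$, and $e_b$ corresponds to $Ne_{\hat b}$.

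The rescaled symbol $\Lambda$ is uniformly Lipschitz. It equals $|k|+O(N^{-1})$ on $\R$, with an exponentially small error away from $k=0$. Hence each Taylor coefficient of the rescaled $H$ and $X$ is bounded and Lipschitz on bounded sets of wave numbers, uniformly in $N$. As $N\to\infty$ they converge to those of the {\it limit system}, which has $h=\infty$ and $(g,\kappa)=(0,1)$ or $(1,0)$, so that $W(k)=|k|^{2\gamma}$.

\subsection{Interaction coefficients}

In this subsection the parameters are arbitrary and the wave numbers are real.

\begin{definition}
A {\it configuration} is a family of modes $(j_1,\ldots,j_n)$, $n\geq4$, with $\sum k_i=0$. It is {\it resonant} if $\sum\om_i=0$. It is {\it regular} if $k_S\neq0$ for $1\leq|S|\leq n-1$, and $\om_S^2\neq W(k_S)$ for $2\leq|S|\leq n-2$.
\end{definition}

Fix a regular configuration. Let $\e_i$ be commuting variables with $\e_i^2=0$, and $\e^S:=\prod_{i\in S}\e_i$. Consider
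\begin{equation}\label{ansatz}
u=\sum_{1\leq|S|\leq n-2}\e^S(\eta_S,-\ii\chi_S)e^{\ii(k_Sx-\om_St)},\qquad(\eta_{\{i\}},\chi_{\{i\}})=(1,\chi_{j_i}).
\end{equation}
The coefficient of $\e^Se^{-\ii\om_St}$ in $dH_{\geq3}(u)[(\eta',-\ii\chi')e^{-\ii k_Sx}]$ is a linear form $Q_1\eta'+Q_2\chi'$, which involves only proper subsets of $S$. We call $(Q_1,Q_2)$ the {\it source} of $S$. The corresponding coefficient of $X_{\geq2}(u)$ is $(\ii Q_2,-Q_1)$. Thus \eqref{WW} holds at order $\e^S$ if and only if, with $(k,\om)=j_S$,
\begin{equation}\label{prop}
\eta_S=\frac{\Lambda(k)Q_1-\om Q_2}{\om^2-W(k)},\qquad
\chi_S=\frac{\om Q_1-(g+\kappa k^2)Q_2}{\om^2-W(k)}=\frac{\om\eta_S+Q_2}{\Lambda(k)}.
\end{equation}
This recursion, of Berends-Giele type \cite{BG}, determines $u$. We define $A^{(i)}$ as the coefficient of $\prod_{l\neq i}\e_l$ in $dH_{\geq3}(u)[e_{j_i}]$ at $t=0$. For later use we note that the component of $(\ii Q_2,-Q_1)e^{-\ii k_jx}$ along $e_{-j}$, in the basis \eqref{modes}, is
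\begin{equation}\label{comp}
\frac{\ii}{2\chi_j}(Q_1+\chi_jQ_2).
\end{equation}

Unfolding the recursion, $A^{(i)}$ is a sum over the trees with leaves $1,\ldots,n$ whose other vertices have valence $\geq3$. A vertex of valence $l$ carries $V_l$. An internal edge carries the linear map \eqref{prop}, where $S$ is the set of leaves that the edge separates from $i$.

\begin{lemma}\label{lem:var}{\bf (Variational characterization)}
Let the configuration be regular and resonant, and let $\mathcal A$ be the coefficient of $\e_1\cdots\e_n$ in $H(u)-\langle\psi\eta_t\rangle$. As a function of the $(\eta_S,\chi_S)$ with $2\leq|S|\leq n-2$, it has a unique critical point, and the critical value $A$ equals $A^{(i)}$ for every $i$. Adding to \eqref{ansatz} terms with $|S|\geq n-1$ does not change $\mathcal A$.
\end{lemma}

\begin{proof}
Stationarity with respect to the coefficients of the complement of $S$ is equation \eqref{prop}. Each monomial of $\mathcal A$ contains exactly one coefficient whose index contains $i$. Hence, at the critical point, only the monomials in which this index is $\{i\}$ contribute, and their sum is $A^{(i)}$. A term with $|S|=n-1$ enters only in the quadratic part of the action, paired with a solution of the linear equation, and gives zero. A term with $|S|=n$ does not enter.
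\end{proof}

We call $A$ the {\it interaction coefficient}. Being a critical value, it is invariant under triangular changes of the unknowns. We use this with the conformal variables of \cite{DKSZ}.

\begin{lemma}\label{lem:conf}{\bf (Conformal variables)}
Let $\kappa=0$, $g=1$. Then $A$ is also the critical value obtained by inserting the ansatz \eqref{ansatz} for $(y,\phi)(t,\alpha)$ in $\langle\mE_2+\mE_3\rangle$, where
\begin{equation}\label{E23}
\mE_2:=\tfrac12\phi\Lambda(D)\phi+\tfrac12y^2-\phi y_t,\qquad
\mE_3:=\tfrac12y^2\xi_\alpha-\phi J(y,\xi),
\end{equation}
$\xi:=-\ii\coth(hD)y$ and $J(f_1,f_2):=\pa_tf_1\,\pa_\alpha f_2-\pa_tf_2\,\pa_\alpha f_1$. In particular $A$ is a sum over trivalent trees, with the same maps \eqref{prop} on the edges.
\end{lemma}

\begin{proof}
Let $y$ be small, periodic (of any period) and of zero average. Define $\eta,\psi$ by $\eta(\alpha+\xi)=y$ and $\psi(\alpha+\xi)=\phi$. Then $\alpha+\xi+\ii y$ is the boundary value of a conformal map from the flat strip of depth $h$ onto the fluid domain. By the conformal invariance of the Dirichlet integral and a change of variable, $H-\langle\psi\eta_t\rangle=\langle\mE_2+\mE_3\rangle$. This gives identities among the multilinear coefficients for all non zero rational wave numbers, and by continuity for real ones. On the expressions \eqref{ansatz} the map $(y,\phi)\mapsto(\eta,\psi)$ is triangular and fixes the terms with $|S|=1$. The claim follows by Lemma \ref{lem:var}.
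\end{proof}

\section{Non-degeneracy properties of the limit system}\label{sec:nondeg}

In this section we only consider the limit system. Let $j_0:=(1,1)$. For a mode $j$ with $|k|<1$, let $T(j)$ be the sum over trees for $(j,-j,j_0,-j_0)$, omitting the tree whose internal edge has zero wave number. Set
\begin{equation}\label{Theta}
\Theta(j):=T(j)/(2\chi_j).
\end{equation}
This is the frequency shift of the mode $j$ induced by the wave $j_0$.

\begin{proposition}\label{prop:nondeg}{\bf (Non-degenerate resonances)}
For arbitrarily large $\nu$ there is a regular resonant configuration $\bj=(\bj_1,\ldots,\bj_\nu)$ such that:
\begin{enumerate}
\item[(a)] the velocities $\bar v_i$ are pairwise distinct and $A(\bj)\neq0$;
\item[(b)] $|\bar k_i|<1$, and for all $S$ and all $l\in\Z\setminus\{0\}$ the point $\bj_S+lj_0$ has non zero wave number and is not a mode, unless $|l|=1$ and $|S|\in\{0,\nu\}$;
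\item[(c)] $\sum_i\Theta(\bj_i)\neq0$;
\item[(d)] $\sum_i\bar k_i/\bar v_i\neq0$ if $\kappa=1$, and $\sum_i\sign\bar k_i=0$ if $\kappa=0$.
\end{enumerate}
\end{proposition}

We start with configurations of four modes, two with positive and two with negative wave number. By \eqref{V3} the source of $\{1,2\}$ is $(2\om_1\om_2,0)$ if $k_1k_2>0$, and it is $(0,2|k_1+k_2|\om_2)$ if $k_1k_2<0$, $|k_2|<|k_1|$. By \eqref{prop}, with $(k,\om)=j_1+j_2$, the tree $\{1,2\}|\{3,4\}$ contributes
\begin{equation}\label{exch}
\frac{4|k|\om_1\om_2\om_3\om_4}{\om^2-W(k)}\ \text{ if }k_1k_2>0,\qquad
-\frac{4|k|W(k)\om_2\om_4}{\om^2-W(k)}\ \text{ if }k_1k_2<0,\ |k_2|<|k_1|,\ |k_4|<|k_3|.
\end{equation}
By \eqref{V4} the tree with one vertex contributes
\begin{equation}\label{cont}
\sum_{6\text{ pairs}}\om_1\om_2\big(|k_1|+|k_2|-|k_1+k_3|-|k_1+k_4|\big)-3\kappa k_1k_2k_3k_4.
\end{equation}

\begin{lemma}\label{lem:base}{\bf (A non zero coefficient)}
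There is a regular resonant configuration with $A\neq0$. If $\kappa=0$ it can be chosen with $\sum\sign k_i=1$.
\end{lemma}

\begin{proof}
{\sc Case $\kappa=1$.} Take $j_1=j_2=(1,1)$, $j_3=(-r^2,r^3)$, $j_4=(r^2-2,-2-r^3)$, where $r\in(0,1)$ solves $(2+r^3)^2=(2-r^2)^3$. The denominators in \eqref{exch} are $-4$ and $(1+r^3)^2-(1-r^2)^3>0$, so the configuration is regular. The tree $\{1,2\}|\{3,4\}$ gives $2r^3(2+r^3)$, the other two trivalent trees give negative numbers, and \eqref{cont} equals
\[
2r^2-2r^5(2+r^3)-4r^3(1-r^2)-3r^2(2-r^2).
\]
Hence $A<r^2\big(2r^4(1-r^2)-4+3r^2\big)<0$.

\smallskip\noindent
{\sc Case $\kappa=0$.} The existence of a non zero five-wave coefficient is known \cite{CW}, \cite{DLZ}. We compute one with Lemma \ref{lem:conf}. For arguments $(y_i,-\ii\chi_i)e^{\ii(k_i\alpha-\om_it)}$ with $|k_1|=|k_2|+|k_3|$, the vertex of $\mE_3$ is
\begin{equation}\label{V3conf}
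2y_1\big[\,|k_1|y_2y_3+(\om_3|k_2|-\om_2|k_3|)(\chi_2y_3-\chi_3y_2)\big].
\end{equation}
The source of $S=\{1,2\}$ is then $(4\om_1\om_2,0)$ if $k_1k_2>0$, and $(-2\om_1\om_2,2\om_1\om_2\om_S)$ if $k_1k_2<0$, $|k_2|<|k_1|$. By \eqref{prop}, $(y_S,\chi_S)$ equals $(2|k_S|,2\om_S)$ in the first case and $(-2|k_1|,-2\om_1)$ in the second.

Consider the configuration $(a,a,b,c,c)$ with $a=(1,1)$, $b=(16,4)$, $c=(-9,-3)$. It is regular, and the coefficients of the single modes and of the pairs are
\[
\begin{array}{c|ccc|ccccc}
&a&b&c&aa&ab&cc&ac&bc\\\hline
k&1&16&-9&2&17&-18&-8&7\\
\om&1&4&-3&2&5&-6&-2&1\\
y&1&1&1&4&34&36&-18&-32\\
\chi&1&1/4&-1/3&4&10&-12&6&-8
\end{array}
\]
Each of the $15$ trivalent trees contributes \eqref{V3conf} evaluated on one mode and two pairs:
\[
\begin{array}{c|cccccc}
&b,aa,cc&b,ac,ac&a,ab,cc&a,ac,bc&c,aa,bc&c,ab,ac\\\hline
\text{number}&1&2&2&4&2&4\\
\text{value}&0&10368&23328&4032&0&-20808
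\end{array}
\]
The sum is $A=288$.
\end{proof}

\begin{lemma}\label{lem:twist}{\bf (Twist)}
On no arc of modes with $0<|k|<1$ is $\Theta$ an affine function of $(k,\om)$.
\end{lemma}

\begin{proof}
Since $\Theta(-j)=-\Theta(j)$ we assume $0<k<1$. By \eqref{exch}, \eqref{cont},
\[
T=\frac{4(1+k)\om^2}{(1+\om)^2-W(1+k)}+\frac{4(1-k)W(1-k)\om^2}{(1-\om)^2-W(1-k)}+2(1-k)\om^2+4k\om-3\kappa k^2.
\]
If $\kappa=0$, then $k=\om^2$, $T=8k\om$ and $\Theta=4\om^4$. If $\kappa=1$, write $k=r^2$, $\om=r^3$. The two denominators are $-r^2(3r^2-2r+3)$ and $r^2(1-r)^2(2r^2+4r+3)$. Hence $\Theta$ is a rational function of $r$ with poles at the roots of $3r^2-2r+3$, and it is not a polynomial.
\end{proof}

We call {\it good} a regular resonant configuration which satisfies (a). Two modes have the same velocity $\gamma\om/k$ only if they are equal or opposite. Near a point with at least two distinct velocities, the resonant configurations form an analytic manifold. A form $\sum c_i\,dk_i$ vanishes on its tangent space if and only if
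\begin{equation}\label{conormal}
c_i=\alpha+\beta v_i\quad\text{for all $i$, for some }\alpha,\beta.
\end{equation}
In particular $dk_i-dk_l$ does not vanish where $j_i=j_l$, $i\neq l$. Thus there are good configurations close to those of Lemma \ref{lem:base}.

\begin{lemma}\label{lem:glue}{\bf (Gluing)}
Let $(j_1,\ldots,j_n)$ and $(j'_1,\ldots,j'_{n'})$ be good, with $j'_{n'}=-j_n$. Then there are good configurations arbitrarily close to $(j_1,\ldots,j_{n-1},j'_1,\ldots,j'_{n'-1})$.
\end{lemma}

\begin{proof}
Let $I,I'$ be the two blocks of indices. Call a set $S$ {\it mixed} if $S\cap I$ and $S\cap I'$ are non empty proper subsets of $I$ and $I'$. By the regularity of the two given configurations, the only non mixed sets which violate regularity are $I$ and $I'$.

We first move each block keeping its sum fixed. A block contains at least three distinct velocities. By \eqref{conormal}, the wave number of any non empty proper subset of a block has non zero differential. Hence we may assume that all the velocities in $I\cup I'$ are distinct, and that $k_S\neq0$ for the mixed sets.

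Suppose that $j_S$ is a mode, with velocity $v_*$, for a mixed $S$. If the differential of $\om_S^2-W(k_S)$ vanished, then by \eqref{conormal}
\[
(v_i-v_*){\bf 1}_S(i)=\alpha+\beta v_i,\qquad i\in I.
\]
One of the sets $I\cap S$, $I\setminus S$ has at least two elements, which determine $\alpha,\beta$. On the other set we get $v_i=v_*$. In the same way $v_*$ is a velocity of the block $I'$, a contradiction. So we may assume that no mixed set violates regularity.

We now move all the modes. By \eqref{conormal} the function $\om_I^2-W(k_I)$ has non zero differential, so the glued point is a limit of regular resonant configurations. Only the trees with the edge $I|I'$ are singular there. By \eqref{prop}, at the glued point
\[
(\om_I^2-W(k_I))\,A\ \longrightarrow\ |k_n|\,A(j_1,\ldots,j_n)\,A(j'_1,\ldots,j'_{n'})\neq0 .\qedhere
\]
\end{proof}

\noindent{\sc Proof of Proposition \ref{prop:nondeg}.}
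The maps $(k,\om)\mapsto(\pm tk,\pm t^\gamma\om)$, $t>0$, with independent signs, are symmetries of the limit system. They act transitively on the modes and preserve good configurations. Iterating Lemma \ref{lem:glue} we get good configurations with arbitrarily many modes.

The number $\sum\sign k_i$ is additive under gluing. If $\kappa=0$, we may glue at each step either a five-wave configuration or its reflection, since both contain wave numbers of both signs. Thus we can achieve $\sum\sign k_i=0$.

Property (b) holds after a dilation with $t$ small. For $|l|\geq2$ this is because $|l|^{\gamma}/|l|$ is bounded away from $1$. For $|l|=1$ we have $|l+t^\gamma\om_S|-|l+tk_S|^\gamma=l(t^\gamma\om_S-\gamma tk_S)+O(t^2)$, which is not zero since $k_S\neq0$ and $\gamma\neq1$.

The properties obtained so far are open. Suppose that a sum $\sum_if(j_i)$, with $f$ smooth, vanishes on an open set of good configurations, with $\nu\geq5$. By \eqref{conormal}, $\frac{df}{dk}(j_i)=\alpha+\beta v_i$. We can vary $j_3$, adjusting $j_4,j_5$, while $j_1,j_2$, and so $\alpha,\beta$, stay fixed. Hence $f$ is affine in $(k,\om)$ on an arc. This is false for $f=\Theta$ by Lemma \ref{lem:twist}, and for $f=k/v=\pm\frac23|k|^{1/2}$ when $\kappa=1$. A small perturbation therefore gives (c) and (d). \hfill$\Box$

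\section{Resonance relations and proof of the main result}\label{sec:relations}

Let $\bj$ be given by Proposition \ref{prop:nondeg}. For $\varrho>0$ small, let $B_i$ be the set of the lattice modes $(k,\om)$ of \eqref{WW} such that $|k/N-\bar k_i|\leq\varrho$ and $\om$ has the sign of $\bar\om_i$. The following theorem is proved in sections \ref{sec:long}-\ref{sec:NF}.

\begin{theorem}\label{thm:rel}{\bf (Resonance relations)}
Let $s\geq1$, $m\geq2$ and $\tau:=5m(s+8)$. There is $R=R(s,m,\nu)\geq m$ with the following property. Let $F=F_m+F_{m+1}+\ldots$ be of order $s$, and assume that $dF[X]$ has no terms of degree $\leq R$. Fix a trigonometric polynomial $u=\sum z_be_b$ and a lattice mode $a$. If $\varrho$ is small enough and $N$ is large enough, then, for all $j_i\in B_i$ such that
\begin{equation}\label{near}
j_1+\ldots+j_\nu+a=(0,\Delta),\qquad0<\Delta\leq3N^{-\tau},
\end{equation}
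we have
\begin{equation}\label{rel}
z_a\sum_{i=1}^\nu\chi_{j_i}^{-1}\,d^2F_m(u)[e_{j_i},e_{-j_i}]+\chi_a^{-1}\,dF_m(u)[e_{-a}]=O(N^{-1}).
\end{equation}
\end{theorem}

\subsection{Diophantine approximation}

We solve \eqref{near} by the method of Davenport-Heilbronn \cite{DH}.

\begin{lemma}\label{lem:waring}{\bf (Density of the sums)}
For all $\tau\geq1$ there is $n_0(\tau)$ with the following property. Let $I$ be a set of $n\geq n_0$ indices and let $\varrho$ be small. There is $\varrho'>0$ such that, for $N$ large and all $(K,\Omega)\in\Z\times\R$ with $|(K/N,\Omega/N^\gamma)-\bj_I|\leq\varrho'$, there are $j_i\in B_i$, $i\in I$, with
\[
k_I=K,\qquad0<\om_I-\Omega<N^{-\tau}.
\]
\end{lemma}

\begin{proof}
Let ${\mathsf S}_i(\alpha,\beta):=\sum_{j\in B_i}e^{2\pi\ii(\alpha\om+\beta k)}$. We claim that, for some $c=c(\tau)>0$,
\begin{equation}\label{weyl}
{\mathsf S}_i(\alpha,\beta)\lesssim N(1+N^\gamma|\alpha|)^{-c},\qquad|\alpha|\leq N^{\tau+1}.
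\end{equation}
Put $Z:=N^\gamma|\alpha|$. For $l\geq2$ the $l$-th derivative in $k$ of the phase is comparable to $\lambda_l:=ZN^{-l}$. By van der Corput's test (\cite{Ti}, Theorems 5.9, 5.11, 5.13),
\[
{\mathsf S}_i\lesssim N\lambda_l^{1/(2^l-2)}+N^{1-2^{2-l}}\lambda_l^{-1/(2^l-2)}.
\]
For $1\leq Z\leq N^{3/2}$ we take $l=2$ and get $NZ^{-1/6}$. For larger $Z$ we take $3\leq l\leq\tau+4$ with $N^{-3/2}\leq\lambda_l\leq N^{-1/2}$, and save a fixed power of $N$. This proves \eqref{weyl}. We choose $n_0$ such that $c(n_0-2)\geq3$.

Let $\varphi\in C_0^\infty(-1,1)$, $\varphi\geq0$, $\varphi=1$ on $[-\frac12,\frac12]$. Set $\Delta_1:=N^{-\tau}/2$, $\Omega':=\Omega+\Delta_1$ and
\[
\mathcal N(\Delta):=\sum_{j_i\in B_i,\ k_I=K}\frac1\Delta\,\varphi\Big(\frac{\om_I-\Omega'}\Delta\Big)
=\int_\R\int_0^1\widehat\varphi(\Delta\alpha)\,e^{-2\pi\ii(\alpha\Omega'+\beta K)}\prod_{i\in I}{\mathsf S}_i\;d\beta\,d\alpha.
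\]
We have to prove that $\mathcal N(\Delta_1)>0$.

Choose $n-2$ of the modes arbitrarily, with $|k_i/N-\bar k_i|\leq\varrho'$. The remaining two have distinct velocities. By the inverse function theorem they can be chosen, with real wave numbers $|k_i/N-\bar k_i|\leq\varrho/2$, so that $j_I=(K,\Omega')$. Rounding them to integers with the same sum changes $\om_I$ by $O(N^{\gamma-1})$. Hence $\mathcal N(\Delta_0)\gtrsim N^{n-1-\gamma}$ for $\Delta_0:=CN^{\gamma-1}$ and $C$ large.

In $\mathcal N(\Delta_1)-\mathcal N(\Delta_0)$ the range $|\alpha|\geq N^{\tau+1}$ is negligible, by the decay of $\widehat\varphi$. Elsewhere we use $|\widehat\varphi(\Delta_1\alpha)-\widehat\varphi(\Delta_0\alpha)|\lesssim\Delta_0|\alpha|$, Parseval's identity in $\beta$ for two of the sums, and \eqref{weyl} for the others. We get
\[
\mathcal N(\Delta_1)-\mathcal N(\Delta_0)\lesssim N^{n-1}\Delta_0\int_\R\frac{|\alpha|\,d\alpha}{(1+N^\gamma|\alpha|)^3}\lesssim N^{n-2-\gamma},
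\]
and the lemma follows.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:jets}}

\begin{lemma}\label{lem:lead}{\bf (Leading term)}
For all $s,m\geq1$ there is $R$ such that, if $F=F_m+F_{m+1}+\ldots$ is of order $s$ and $dF[X]$ has no terms of degree $\leq R$, then $F_m$ is a polynomial in $H_2$ and $P$.
\end{lemma}

\begin{proof}
We have $dF_m(u)[Lu]=0$. This forces $F_m=0$ if $m=1$, so let $m\geq2$. Take $\tau$ as in Theorem \ref{thm:rel}, then $\bj$ with $\nu\geq3n_0(\tau)$, and then $R$.

Let $\mL=-\mL$ be a finite set of lattice modes which contains those with $|k|=1$. Let $u=\sum_{a\in\mL}z_ae_a$ be real, with all $z_a\neq0$. Set
\[
f(j):=\chi_j^{-1}d^2F_m(u)[e_j,e_{-j}],\qquad r_a:=(\chi_az_a)^{-1}dF_m(u)[e_{-a}].
\]

\noindent{\sc Step 1: $r_a$ is an affine function of $a\in\mL$.}
Split the indices into three sets $I_1,I_2,I_3$, each with at least $n_0$ elements. Let $c_l:=(\lfloor N\bar k_{I_l}\rfloor,N^\gamma\bar\om_{I_l})$ for $l=1,2$, and $c_3:=-c_1-c_2$. For each $x$ in a large fixed ball of $\Z\times\R$, choose modes $j_i$, $i\in I_l$, by Lemma \ref{lem:waring} with $(K,\Omega)=c_l+x$. Define $f_l(x):=\sum_{i\in I_l}f(j_i)$. By Theorem \ref{thm:rel},
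\begin{equation}\label{pex}
f_1(x_1)+f_2(x_2)+f_3(x_3)+r_a=O(N^{-1})\qquad\text{if }x_1+x_2+x_3=-a,\ a\in\mL.
\end{equation}
Keeping $a$ and $x_3$ fixed, we get $f_1(x+x')+f_2(0)=f_1(x)+f_2(x')+O(N^{-1})$. Subtracting the same relation at $x=0$, we see that $\varphi:=f_1-f_1(0)$ satisfies
\[
\varphi(x+x')=\varphi(x)+\varphi(x')+O(N^{-1}).
\]
We now use the doubling argument of Hyers \cite{Hy}. For each $N$ the function $t\mapsto\varphi(0,t)-t\varphi(0,1)$ is bounded on $[0,1)$. Its value at the fractional part of $2t$ is twice its value at $t$, up to $O(N^{-1})$. So its supremum norm is $O(N^{-1})$. It follows that $\varphi(k,\om)=k\varphi(1,0)+\om\varphi(0,1)+O(N^{-1})$ on bounded sets.

By \eqref{pex} with $x_2=x_3=0$, the vector $(r_a)_{a\in\mL}$ is at distance $O(N^{-1})$ from the subspace of the affine functions of $a$. It does not depend on $N$, so $r_a=\alpha_0+\alpha_1\om_a+\alpha_2k_a$.

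\smallskip\noindent{\sc Step 2: conclusion.}
The identity $dF_m(u)[Lu]=0$ reads $\sum_a\om_a\chi_a|z_a|^2r_a=0$. The weights $\om_a\chi_a|z_a|^2$ are positive and even in $a$, hence $\alpha_0=0$. Therefore
\[
z_{-a}\pa_{z_{-a}}F_m=\chi_a(\alpha_1\om_a+\alpha_2k_a)\,z_az_{-a}=z_a\pa_{z_a}F_m.
\]
Thus, on the span of $\mL$, $F_m$ is a polynomial in the actions $z_az_{-a}$. By \eqref{H2P} its gradient with respect to the actions is a combination of the constant gradients of $H_2$ and $P$. So it is a polynomial in $H_2$ and $P$. This polynomial is unique, because $H_2$ and $P$ are already independent on the modes with $|k|=1$. Hence it does not depend on $\mL$.
\end{proof}

\noindent{\sc Proof of Theorem \ref{thm:jets}.}
Take the largest of the numbers $R$ of Lemma \ref{lem:lead} for the degrees $1,\ldots,m$. Subtract from $F$ its constant term. If the first non zero term has degree $\leq m$, it is a homogeneous polynomial $Q(H_2,P)$. Then $F-Q(H,P)$ satisfies the same assumptions and starts at a higher degree. We conclude by induction. \hfill$\Box$

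\medskip\noindent{\sc Proof of Theorem \ref{thm:main}.}
The first statement follows from Theorem \ref{thm:jets}. The series $\Phi$ is unique because $H_2$ and $P$ are algebraically independent.

Let $F$ be analytic. Its Taylor series $\Phi(H,P)$ is translation invariant. Let $\om:=\sqrt{W(1)}$, $\chi:=\om/\Lambda(1)$, and restrict to the complex subspace
\[
u=t\,(e_{(1,\om)}+e_{(1,-\om)})+z_1e_{(-1,-\om)}+z_2e_{(-1,\om)}.
\]
By translation invariance $F$, $H$ and $P$ are convergent series in $(tz_1,tz_2)$. The linear parts of $H$ and $P$ are $2\om\chi(tz_1+tz_2)$ and $2\chi(tz_1-tz_2)$. By the inverse function theorem $\Phi$ converges. The analytic functions $F$ and $\Phi(H,P)$ have the same Taylor series, so they coincide near the origin. \hfill$\Box$

\section{Interaction with a long wave}\label{sec:long}

From now on we work with the rescaled system. We denote by $j_1,\ldots,j_\nu$ modes of that system close to $\bj_1,\ldots,\bj_\nu$, and by $a$ a fixed lattice mode of \eqref{WW}. We write $\hat a=(k',\om')$ and assume
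\begin{equation}\label{near2}
j_1+\ldots+j_\nu+\hat a=(0,\delta),\qquad|\delta|\leq N^{-2}.
\end{equation}
The next result is an analogue of Weinberg's soft theorem \cite{We}. See \cite{CHJL} for soft limits of deep water gravity amplitudes.

\begin{proposition}\label{prop:long}{\bf (Long wave)}
If $N$ is large and the $j_i$ are close to the $\bj_i$, then $(j_1,\ldots,j_\nu,\hat a)$ is regular. Moreover there is a number $A$ such that
\[
|A|\gtrsim N^{-1},\qquad A^{(1)},\ldots,A^{(\nu)},A^{(a)}=A+O(N^3|\delta|).
\]
\end{proposition}

\begin{proof}
Since $\bj$ is regular, the only small denominators are those of the sets $\{i,a\}$ and of their complements. They equal
\begin{equation}\label{smallden}
2\om_i(\om'-v_ik')+O(\om'^2+k'^2+|\delta|),
\end{equation}
whose modulus is $\gtrsim N^{-1}$. A tree contains at most one of them, and $\chi_{\hat a}\lesssim N^{1/2}$. Hence each tree is Lipschitz in the high wave numbers and frequencies, with constant $O(N^3)$. Since $v_1\neq v_2$, we can make the configuration resonant by moving $k_1,k_2$ by opposite amounts $O(|\delta|)$. Let $A$ be the interaction coefficient of the new configuration.

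It remains to bound $A$ from below when $\delta=0$. Below, $o(1)$ refers to the limit $N\to\infty$, $j_i\to\bj_i$.

\smallskip\noindent{\sc Case $\kappa=1$.}
Here $\chi_{\hat a}=N^{-1/2}\chi_a$. Any vertex adjacent to the leaf $a$ is $O(N^{-1})$. Indeed the capillary terms contain the factor $k'$. If the long wave enters the kinetic energy through $\psi$, we get a factor $k'$ or $\Lambda(k')$, by \eqref{words}. If it enters through $\eta$, we replace $k'$ by $0$ and $\Lambda(k)$ by $|k|$, with an error $O(N^{-1})$. The result is zero, because $G(\eta+{\rm const})=G(\eta)$ in infinite depth.

Therefore the trees with no small denominator contribute $O(N^{-1})$. By \eqref{V3}, the source of $S=\{i,a\}$ is
\begin{equation}\label{softsource}
Q_1=\chi_{\hat a}\chi_{j_i}\big(k_ik'+\Lambda(k_i)\Lambda(k')\big),\qquad
Q_2=\chi_{\hat a}\big(-k_Sk'+\Lambda(k_S)\Lambda(k')\big),
\end{equation}
up to an exponentially small term. Thus $\Lambda(k_S)Q_1-\om_SQ_2=2\chi_{\hat a}\om_ik_ik'(1+o(1))$. By \eqref{prop} and \eqref{smallden},
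\[
(\eta_S,\chi_S)=-\chi_{\hat a}\frac{k_i}{v_i}\big((1,\chi_{j_i})+o(1)\big).
\]
The trees with the edge $\{i,a\}$ are the trees with leaves $1,\ldots,\nu$, in which the leaf $i$ carries this vector. Hence
\[
N^{1/2}A=-\chi_a\Big(\sum_i\bar k_i/\bar v_i\Big)A(\bj)+o(1).
\]
The limit is not zero by Proposition \ref{prop:nondeg}-(a),(d).

\smallskip\noindent{\sc Case $\kappa=0$.}
We use Lemma \ref{lem:conf}, and multiply the long wave by $N$, so that the critical value is $NA$. The long wave is
\[
Y:=N{\mathtt e},\qquad{\mathtt e}:=\e_ae^{\ii(k'\alpha-\om't)},\qquad\Psi:=-\ii\chi_{\hat a}Y,\qquad\Xi:=-\ii\coth(hk_a)Y.
\]
On multiples of ${\mathtt e}$ the derivative $\pa_t$ is $O(N^{-1/2})$ and $\pa_\alpha$ is $O(N^{-1})$. The functions $V:=\Psi_\alpha$ and $B:=Y_t$ are $O(N^{1/2})$. Moreover $\Psi_t=-Y$, so that $V_t=-Y_\alpha$.

Let now $(y,\phi)$ denote the sum of all the other terms of the ansatz. Their wave numbers are bounded away from zero. On them we replace $\Lambda(D)$ by $|D|=\mH\pa_\alpha$, and $\xi$ by $\mH y$, where $\mH:=-\ii\sign(D)$. After an exponentially small readjustment of the $j_i$, this changes $A$ by an exponentially small amount. The operator $\mH$ is antisymmetric, satisfies $\mH^2=-1$, and on these terms it commutes with the multiplication by ${\mathtt e}$.

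We write $\cong$ for the equality of the coefficients of $\e_1\cdots\e_\nu\e_a$. We can integrate by parts in $\alpha$ and in $t$. For example $wJ(f_1,f_2)\cong-w_tf_1\pa_\alpha f_2+w_\alpha f_1\pa_tf_2$. The action is $\mE_2+\mE_3+\mE_a$, where $\mE_a$ is the part of the cubic terms which is linear in the long wave. Using $\Psi_t=-Y$,
\[
\mE_a\cong\tfrac12\Xi_\alpha y^2-Vy\xi_t-\phi\,(B\xi_\alpha-\Xi_ty_\alpha+\Xi_\alpha y_t-Y_\alpha\xi_t).
\]
We perform two triangular changes of unknowns. Since $\e_a^2=0$, each of them just adds to $\mE_a$ the first variation of $\mE_2+\mE_3$. We neglect the cubic terms with coefficients $O(N^{-1/2})$. They occur only in trees with no small denominator, and contribute $O(N^{-1/2})$.

\smallskip\noindent{\it Step 1: good unknown.} Replace $\phi$ by $\phi+By+V\xi$, and $y$ by $y+Y_\alpha\xi$, so that $\xi$ becomes $\xi-Y_\alpha y$. The variation of $\mE_2$ is
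\[
\cong\phi\,(B\xi-Vy)_\alpha+\tfrac12B_ty^2+Vy\xi_t-\phi\,(B_\alpha\xi+Y_\alpha\xi_t).
\]
The variation of $\mE_3$ is
\[
\cong Y_\alpha y\xi\xi_\alpha-BJ(y^2/2,\xi)-VJ(y,\xi^2/2)\cong(Y_\alpha+V_t)\,y\xi\xi_\alpha+\tfrac12B_ty^2\xi_\alpha=\tfrac12B_ty^2\xi_\alpha.
\]
Thus $\mE_a$ is replaced by
\begin{equation}\label{Ea1}
\tfrac12(\Xi_\alpha+B_t)y^2+\phi\big((\Xi_t-V)y_\alpha-\Xi_\alpha y_t-V_\alpha y\big)+\tfrac12B_ty^2\xi_\alpha.
\end{equation}

\noindent{\it Step 2: space and time reparametrization.} Define multiples $\beta,\sigma,\rho,\theta$ of ${\mathtt e}$ by
\[
\beta_t=\Xi_t-V,\qquad\sigma=\beta_\alpha-\Xi_\alpha,\qquad\rho=(\sigma+B_t)/4,\qquad\theta_t=2\rho.
\]
Then $\sigma_t=-V_\alpha$ and $\sigma_{tt}=Y_{\alpha\alpha}$. Hence $\sigma=(k_a/\om_a)^2{\mathtt e}$, while $B_t=-\om_a^2{\mathtt e}$. In particular $\rho_t$ and $\theta_\alpha$ are $O(N^{-1/2})$.

Replace $y$ by $y+\beta y_\alpha+\theta y_t+(\sigma-\rho)y$, and $\phi$ by $\phi+\beta\phi_\alpha+\theta\phi_t+\rho\phi$. The variations of the five terms in \eqref{E23} are
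\[
\begin{array}{c|l}
\tfrac12\phi|D|\phi&(2\rho-\theta_t)\tfrac12\phi|D|\phi+\tfrac12\theta_\alpha\phi\mH\phi_t\\[2pt]
\tfrac12y^2&(2\sigma-2\rho-\beta_\alpha-\theta_t)\tfrac12y^2\\[2pt]
\phi y_t&(\sigma-\beta_\alpha)\phi y_t+\beta_t\phi y_\alpha+(\sigma-\rho)_t\phi y\\[2pt]
\tfrac12y^2\xi_\alpha&(3\sigma-3\rho-\theta_t)\tfrac12y^2\xi_\alpha\\[2pt]
\phi J(y,\xi)&(2\sigma-\rho)\phi J(y,\xi).
\end{array}
\]
Adding them to \eqref{Ea1}, with the signs of \eqref{E23}, we obtain
\begin{equation}\label{Ea2}
(2\sigma-\rho)\mE_3+\rho_t\,\phi y+\tfrac12\theta_\alpha\,\phi\mH\phi_t,
\qquad2\sigma-\rho=C_a{\mathtt e},\quad C_a:=\frac{7k_a^2}{4\om_a^2}+\frac{\om_a^2}4 .
\end{equation}

\noindent{\it Step 3: evaluation.} A trivalent tree with $\nu$ leaves has $\nu-2$ vertices. So the first term in \eqref{Ea2} contributes $(\nu-2)C_aA(\bj)+o(1)$.

The two quadratic terms are $O(N^{-1/2})$, so they matter only next to a leaf $i$, where the denominator is $2\om_i\om'(1+o(1))$. Let $(Q_1,Q_2)$ be the source that they produce there. By \eqref{prop} the leaf $i$ gets multiplied by $|k_i|(Q_1-\chi_{j_i}Q_2)/(2\om_i\om')$, up to $o(1)$. At leading order $Q_1-\chi_{j_i}Q_2$ is the polarized quadratic form, evaluated on the linear waves $j_i$ and $-j_i$. For $\phi y$ this value is zero. For $\frac12\phi\mH\phi_t$ it is $-\sign(k_i)\om_i\chi_{j_i}^2$. Since $|k_i|\chi_{j_i}^2=1$, the factor is $\sign(k_i)$ times a bounded number independent of $i$. These contributions cancel by Proposition \ref{prop:nondeg}-(d). Therefore
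\[
NA=(\nu-2)C_aA(\bj)+o(1),
\]
and the limit is not zero.
\end{proof}

\section{Normal form near a Stokes wave}\label{sec:NF}

In this section we prove Theorem \ref{thm:rel}. The modes $j_i$ are the rescalings of those in \eqref{near}. Thus \eqref{near2} holds with $0<\delta\leq3N^{-\tau}$. We now denote by $j_0$ the mode of the rescaled system with wave number $1$ and positive frequency. It converges to $(1,1)$.

\subsection{Small divisors}

We introduce commuting formal variables and attach a mode to each of them:
\begin{itemize}
\item $\zeta_1,\ldots,\zeta_\nu$, with $\zeta_i^2=0$, and the modes $j_1,\ldots,j_\nu$;
\item $w_+,w_-$, with the modes $\pm j_0$;
\item $z_b$, for every lattice mode $b$ of \eqref{WW}, with the mode $\hat b$.
\end{itemize}
We set $p:=w_+w_-$ and $\Pi:=\zeta_1\cdots\zeta_\nu$. For a monomial $M=\zeta^Sw_+^{l_+}w_-^{l_-}z^\mu$ we define
\[
q:=|S|,\qquad l:=l_+-l_-,\qquad j_\mu:=\sum_b\mu_b\,b,\qquad j_M=(k_M,\om_M):=j_S+lj_0+\widehat{j_\mu}.
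\]
In all the statements below the monomials are {\it fixed}, $N$ is large and $\varrho$ is small. The constants may depend on the monomials. Only finitely many monomials are used in the whole proof.

We call $M$ {\it exceptional} if $q\in\{0,\nu\}$ and $|l|\leq1$, or if $q\in\{1,\nu-1\}$ and $l=0$. In this case \eqref{near2} gives
\[
j_M=j_*+\hat c+(0,\delta'),\qquad j_*\in\{0,\pm j_0,\pm j_1,\ldots,\pm j_\nu\},
\]
where $(c,\delta')=(j_\mu,0)$ if $q\leq1$, and $(c,\delta')=(j_\mu-a,\delta)$ if $q\geq\nu-1$. The point $c$ does not depend on $N$. We call an exceptional monomial {\it resonant} if $j_*\neq0$ and $c=0$, or if $j_*=0$ and $c$ is a mode of \eqref{WW}. Then $j_*+\hat c$ is a mode, which we call the {\it target} of $M$.

\begin{lemma}\label{lem:div}
Let $k_M\neq0$ and let $j$ be one of the two modes with wave number $k_M$. If $M$ is not exceptional, then $|k_M|\gtrsim1$ and $|\om_M-\om_j|\gtrsim1$. In general $|\om_M-\om_j|\gtrsim N^{-3/2}$, unless $M$ is resonant with target $j$.
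\end{lemma}

\begin{proof}
The first claim follows from the regularity of $\bj$ and Proposition \ref{prop:nondeg}-(b). Let $M$ be exceptional and $c=(k_c,\om_c)$. If $j_*=0$, the divisor is $\delta'$ plus $N^{-\gamma}$ times a number independent of $N$, which vanishes only in the resonant case. If $j_*\neq0$, one of the two divisors is close to $2\om_*$. The other is $N^{-\gamma}\om_c-N^{-1}v_*k_c+O(N^{-2})$. Since $\gamma\neq1$ and $v_*\neq0$, its modulus is $\gtrsim N^{-3/2}$ if $c\neq0$.
\end{proof}

\subsection{Formal conjugation}

We follow the parameterization method \cite{CFL}. Let $0<\lambda\leq N^{-4}$. We construct formal series $U=\sum U_MM$ and $E=\sum E_MM$, with coefficients in $\C^2e^{\ii k_Mx}$ (zero if $k_M=0$), and a derivation $\mD=\mD_1+\mD'$, such that
\begin{equation}\label{conj}
X(U)=\mD U+E .
\end{equation}
The linear part of $U$ is
\[
U_1:=\sum_i\zeta_ie_{j_i}+\lambda\Big(w_+e_{j_0}+w_-e_{-j_0}+\sum_bz_be_{\hat b}\Big),
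\]
and $\mD_1M:=-\ii\om_MM$. The target of a resonant monomial with $q\leq1$ is the mode of a variable $v(M)$, namely $\zeta_i$, $w_\pm$ or $z_c$. We look for $\mD'v=\sum c_MM$, where the sum runs over the resonant monomials of degree $\geq2$ with $q\leq1$ and $v(M)=v$. Since $\mD'\zeta_i$ is divisible by $\zeta_i$, this is compatible with $\zeta_i^2=0$.

The coefficient in \eqref{conj} of a monomial $M$ of degree $\geq2$ is
\begin{equation}\label{homol}
(L+\ii\om_M)U_M+\Sigma_M=c_MU_{v(M)}+E_M .
\end{equation}
Here $\Sigma_M$ is the coefficient of $M$ in $X_{\geq2}(U)-\mD'U_{\geq2}$. It depends on finitely many coefficients of lower degree.

We decompose $\Sigma_M$ in the basis \eqref{modes}. If $M$ is resonant, the component along the target defines $c_MU_{v(M)}$ when $q\leq1$, and $E_M$ when $q\geq\nu-1$. The other components are removed by $U_M$. Should one of their divisors vanish, we put that component in $E_M$, so that \eqref{conj} holds for every $N$. By Lemma \ref{lem:div} this does not happen for fixed $M$ and large $N$.

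\begin{lemma}\label{lem:est}
Let $\rho:=\lambda N^{1/2}$. For $M$ of degree $\geq2$ we have $c_M\lesssim N^{-2}$, $E_M\lesssim N^3$ and
\[
\begin{array}{c|ccccc}
&q=0&q=1&2\leq q\leq\nu-2&q=\nu-1&q=\nu\\\hline
\Sigma_M\lesssim&\rho^2&\rho&1&1&N^2\\
U_M\lesssim&N^2\rho^2&N^2\rho&1&N^2&N^4 .
\end{array}
\]
\end{lemma}

\begin{proof}
For $N^{-1}\leq|k|\lesssim1$ we have $N^{-1/2}\lesssim|\chi_j|\lesssim N^{1/2}$. Hence the spectral projectors of $L$ are $O(N^{1/2})$. By Lemma \ref{lem:div}, $U_M\lesssim N^2|\Sigma_M|$ in general, and $U_M\lesssim|\Sigma_M|$ if $2\leq q\leq\nu-2$.

We argue by induction on the degree. Since $\rho\leq N^{-3}$, the coefficients of $U$ of lower degree, including the linear ones, are $O(\rho)$ if $q=0$ and $O(1)$ if $1\leq q\leq\nu-2$. The contribution of $X_{\geq2}(U)$ is bounded by a sum of products $|U_{M_1}|\cdots|U_{M_n}|$, with $n\geq2$ and $M=M_1\cdots M_n$. It satisfies the first row of the table.

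The derivation $\mD'$ preserves $q$. So the contribution of $\mD'U_{\geq2}$ is bounded by $N^{-2}$ times the second row, and it also satisfies the first row. Finally $c_M\lesssim N^{1/2}\rho^2/\lambda=N\rho$ if $q=0$, $c_M\lesssim\rho$ if $q=1$, and $E_M\lesssim N^{5/2}$.
\end{proof}

We now fix
\[
\lambda:=N^{-s-8}.
\]
By the definition of the resonant monomials, $\mD$ preserves $S$, $l$ and $j_\mu$. It lowers neither the degree in $w$ nor the degree in $z$. For each variable $v$,
\begin{equation}\label{Omega}
\mD v=-\ii\,\Omega_v(p)\,v+\text{terms of higher degree in }z,
\end{equation}
where $\Omega_v$ is a formal power series.

\begin{lemma}\label{lem:freq}{\bf (Frequency expansion)}
We have $\Omega_{w_+}+\Omega_{w_-}=0$. If $z^\mu$ has frequency $\om_\mu=\om_a$, then
\[
\Omega^\mu(p)=\sum_{n\geq0}\Omega^\mu_n\,p^n:=\sum_i\Omega_{\zeta_i}(p)+\sum_b\mu_b\,\Omega_{z_b}(p)
\]
satisfies $\Omega^\mu_0=\delta$, $|\Omega^\mu_1|\gtrsim\lambda^2$, and $\Omega^\mu_n\lesssim\lambda^2$ for $n\geq2$.
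\end{lemma}

\begin{proof}
At $\zeta=0$, $z=0$ the error $E$ vanishes, so $\mD(P\circ U)=0$. There $P\circ U$ is a series in $p$ with non zero linear term. Hence $\mD p=0$, which is the first claim. The value of $\Omega^\mu_0$ follows from \eqref{near2}.

The coefficient of $p^n$ in $\Omega_v$ is homogeneous of degree $2n$ in $\lambda$. By Lemma \ref{lem:est} it is bounded when $\lambda=N^{-4}$. Hence it is $O((\lambda N^4)^{2n})=O(\lambda^n)$.

Let $j$ be the mode of $v=\zeta_i$ or $v=z_b$. By \eqref{comp} and \eqref{homol} with $M=vp$, the coefficient of $p$ in $\Omega_v$ is $\lambda^2T(j)/(2\chi_j)$. Here $T$ is defined as in section \ref{sec:nondeg}, but for the rescaled system. For $v=\zeta_i$ the quotient $T(j_i)/(2\chi_{j_i})$ is close to $\Theta(\bj_i)$.

For $j=\hat b$ the quotient tends to zero. Indeed, in \eqref{V4} the term of the pair $(j_0,-j_0)$ is exponentially small, and all the other terms are $O(|\chi_{\hat b}|N^{-1})$. In the two trivalent trees the sources are $O(|\chi_{\hat b}|N^{-1})$, as in \eqref{softsource}, and the denominators are $\gtrsim N^{-1}$. Thus $T(\hat b)/\chi_{\hat b}\lesssim(1+|\chi_{\hat b}|)N^{-1}\lesssim N^{-1/2}$. The lower bound for $\Omega_1^\mu$ follows from Proposition \ref{prop:nondeg}-(c).
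\end{proof}

\begin{lemma}\label{lem:E}
At $w_\pm=0$ the series $E$ has no terms of degree $<\nu$. Its part of degree $\nu$ is
\[
\sum_{i=1}^\nu\frac{\ii A^{(i)}}{2\chi_{j_i}}\,\lambda z_a\Big(\prod_{i'\neq i}\zeta_{i'}\Big)e_{-j_i}+\frac{\ii A^{(a)}}{2\chi_{\hat a}}\,\Pi\,e_{-\hat a},
\]
where $A^{(i)}$, $A^{(a)}$ are the coefficients of Proposition \ref{prop:long}.
\end{lemma}

\begin{proof}
The displayed monomials are the only resonant ones with $q\geq\nu-1$ and degree $\leq\nu$. None of their proper divisors of degree $\geq2$ is resonant. Hence $\mD'$ does not contribute, and \eqref{homol} for these divisors is the recursion \eqref{prop}. We conclude by \eqref{comp}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rel}}

Let $n_*:=\lceil s\nu\rceil+4$ and $R:=\nu+m+2mn_*$. We express $F$ in the rescaled variables. By \eqref{order} and \eqref{scal}, the form $F_n$ is $O(N^{sn})$ on bounded sets of wave numbers. By \eqref{conj}, up to degree $R$,
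\begin{equation}\label{ident}
\mD(F\circ U)=-dF(U)[E].
\end{equation}
For $\mu$ with $\om_\mu=\om_a$, let $Y^\mu_n$ be the coefficient of $\Pi z^\mu p^n$ in $F\circ U$, and let $Y^\mu(p):=\sum_nY^\mu_np^n$. Note that $|\mu|\geq1$, since $\om_a\neq0$.

\smallskip\noindent{\sc Step 1: a priori bounds.}
In a multilinear term of $F$, an argument with $q=0$ costs a factor $N^s\rho\leq1$. At most $\nu$ arguments have $q\geq1$. By Lemma \ref{lem:est},
\begin{equation}\label{apriori}
Y^\mu_n\lesssim N^{s\nu+4}\leq N^{n_*}.
\end{equation}
In $dF(U)[E]$ the argument coming from $E$ has $q\geq\nu-1$. So at most one other argument has $q\geq1$, and then it has $q=1$. Therefore the coefficient of $\Pi z^\mu p^n$ in $dF(U)[E]$ is $O(N^{2s+3})$. Neither exponent depends on $n$, and the second does not depend on $\nu$.

By \eqref{Omega} and Lemma \ref{lem:freq}, the identity \eqref{ident} gives, up to degree $R$,
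\begin{equation}\label{DYZ}
\Omega^\mu(p)\,Y^\mu(p)=Z^\mu(p).
\end{equation}
Here $Z^\mu_n$ is $-\ii$ times the coefficient of $\Pi z^\mu p^n$ in $dF(U)[E]$, plus a finite linear combination, with bounded coefficients, of numbers $Y^{\mu'}_{n'}$ with $|\mu'|<|\mu|$, $\om_{\mu'}=\om_a$ and $n'\leq n$.

\smallskip\noindent{\sc Step 2: division.}
We solve \eqref{DYZ} by dividing by $\Omega^\mu_1$ rather than by $\delta$:
\[
\Omega^\mu_1Y^\mu_n=Z^\mu_{n+1}-\delta\,Y^\mu_{n+1}-\sum_{r=2}^{n+1}\Omega^\mu_rY^\mu_{n+1-r}.
\]
Set $y_n:=\max_{r\leq n}|Y^\mu_r|$. Since $\delta\leq\lambda^2N^{-1}$, Lemma \ref{lem:freq} and an induction on $n$ give
\[
y_n\lesssim\lambda^{-2}\max_{r\leq n+1}|Z^\mu_r|+N^{-1}y_{n+1}.
\]
We iterate this inequality $n_*$ times and use \eqref{apriori}. This gives
\[
y_n\lesssim\lambda^{-2}\max_{r\leq n+n_*}|Z^\mu_r|+1.
\]
By induction on $|\mu|\leq m-1$ we conclude that
\begin{equation}\label{Ybound}
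Y^\mu_n\lesssim N^{2s+3}\lambda^{-2|\mu|},\qquad n\leq(m-1-|\mu|)\,n_* .
\end{equation}
We have used \eqref{ident} only up to degree $R$. The exponents in \eqref{Ybound} do not depend on $\nu$.

\smallskip\noindent{\sc Step 3: the relation at $p=0$.}
By Lemma \ref{lem:E}, the coefficient of $\Pi z^\mu$ in $dF(U)[E]$ vanishes if $|\mu|<m-1$. Since $\delta\neq0$, \eqref{DYZ} gives inductively $Y^\mu_0=0$ for these $\mu$.

Let $|\mu|=m-1$ and $u':=\sum z_be_{\hat b}$. By \eqref{DYZ} and Lemma \ref{lem:E}, the number $\delta Y^\mu_0$ is the coefficient of $z^\mu$ in
\begin{equation}\label{final}
\frac{\lambda^{m-1}}2\Big(z_a\sum_i\frac{A^{(i)}}{\chi_{j_i}}\,d^2F_m(u')[e_{j_i},e_{-j_i}]+\frac{A^{(a)}}{\chi_{\hat a}}\,dF_m(u')[e_{-\hat a}]\Big).
\end{equation}
All the monomials of \eqref{final} have $\om_\mu=\om_a$, because $F_m$ is invariant under the linear flow. We now give the $z_b$ the values of the coefficients of $u$, of which finitely many are non zero. By \eqref{Ybound} the parenthesis in \eqref{final} is $O(\delta N^{2s+3}\lambda^{-3(m-1)})$.

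We replace $A^{(i)}$ and $A^{(a)}$ by the number $A$ of Proposition \ref{prop:long}. The error is $O(\delta N^{4+(s+1)m})$. Then we divide by $A$, which loses at most a factor $N$. Finally we return to the original variables, which multiplies all the terms by the same factor $N^{m+1-\gamma}$. We obtain that the left hand side of \eqref{rel} is $O(\delta N^{4m(s+8)})$. Since $\delta\leq3N^{-\tau}$ and $\tau=5m(s+8)$, this is $O(N^{-1})$. \hfill$\Box$

\end{document}
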